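# Exact strength of the thermal Griffiths singularity in the two dimensional random bond Ising ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the square lattice Ising ferromagnet with two-valued random bonds, we determine how singular the zero-field temperature dependence is above criticality, at every concentration and every ratio of the couplings. The averaged free energy, susceptibility and second-moment correlation length are smooth, with $k$th derivatives at most $C^{k+1}(k!)^{3/2+\varepsilon}$. Nevertheless every temperature in the Griffiths phase is singular. The nearest partition function zero of an $N\times N$ sample lies at distance $(\ln N)^{-1/2+o(1)}$ from it, and for the mean absolute derivatives of the bond energy the exponent $3/2$ is exact.

---

Bond disorder lowers the critical temperature of an Ising ferromagnet below that of the pure system built from its strongest bonds. Between the two temperatures lies the Griffiths phase, where a sample contains arbitrarily large regions that would be ordered or critical on their own. Griffiths [1] showed for diluted magnets that such regions make the magnetization nonanalytic in the field. Their effect on the temperature dependence in zero field is less clear, because no Lee–Yang theorem locates the zeros in complex temperature.

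Thermal essential singularities were found for layered disorder [2,3]. For independent bonds in two dimensions the proposals conflict. Nieuwenhuizen [4] argued for thermal singularities related to Lifshitz tails, and Ziegler [5] for two isolated singular points. Kim [6] measured the susceptibility and correlation length at concentration $1/2$ for three coupling ratios. He saw no divergence or jump above criticality and concluded that there is no Griffiths singularity.

The closest rigorous results we know give smoothness in perturbative regimes. Following the multiscale expansion of Fröhlich and Imbrie [7], infinite differentiability was proved at high temperature [8], and in two dimensions when supercritical bonds are sufficiently rare [9]. These works leave analyticity undecided.

In this paper we prove smoothness up to the divergence of the susceptibility. We also prove that a thermal singularity is present throughout the Griffiths phase, with matching upper and lower exponents. No parameter is assumed small or generic, so all the models simulated in [6] are covered.

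The method has two halves. We first show that no region with $n$ bonds has a zero closer than $n^{-1/2-o(1)}$ to the physical temperatures, and we patch such regions together. We then construct, for each temperature in the Griffiths phase, a pattern attaining this distance, and show that its effect cannot cancel against the rest of the sample.

The model is
$$H=-\sum_e J_e\sigma_e,\qquad \sigma_e=\sigma_x\sigma_y\ \text{ for an edge } e=xy \text{ of } \mathbb Z^2. \tag{1}$$
The $J_e$ are independent, equal to $J$ with probability $p\in(0,1)$ and to $J'\in(0,J)$ otherwise. We write $\mathbb P,\mathbb E$ for the disorder, $|x|$ for the maximum norm, $\Lambda_N(x)=\{y:|y-x|\le N\}$ and $\Lambda_N=\Lambda_N(0)$. Boundary conditions are free.

Let $Z_N(z)=\sum_\sigma e^{-zH}$ on $\Lambda_N$, and let $r_N(\beta)$ be the distance from $\beta$ to the nearest zero of $Z_N$. Let $\tau_{xy}(\beta)$ be the infinite-volume value of $\langle\sigma_x\sigma_y\rangle$. The bond energy $\mathcal E(\beta)$ is $\tau_{xy}$ for a fixed edge $xy$. Put
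$$f=\lim_N\frac{\mathbb E\ln Z_N}{|\Lambda_N|},\quad \chi_0=\sum_x\tau_{0x},\quad \chi=\mathbb E\chi_0,\quad \xi^2=\frac1{4\chi}\sum_x(x_1^2+x_2^2)\,\mathbb E\tau_{0x}. \tag{2}$$

With $K_c=\frac12\ln(1+\sqrt2)$, define $\beta_G=K_c/J$ and $\beta_c=\sup\{\beta:\chi(\beta)<\infty\}$. Griffiths' inequalities give $\beta_c\le K_c/J'$. They also make correlations concave in each $\tanh\beta J_e$, so by Jensen's inequality $\chi<\infty$ when $\mathbb E\tanh\beta J_e<\tanh K_c$ (cf. [10]). Hence $\beta_G<\beta_c$.

Positive constants $c,C$ may depend on the model, the temperatures considered and $\varepsilon$.

**Theorem 1.** *Let $I\subset(0,\beta_c)$ be a compact interval and $0<\varepsilon\le1/2$. Almost surely $\tau_{0x}$ and $\chi_0$ are smooth on $I$, and*
$$\Big(\mathbb E\sup_I|\tau_{0x}^{(k)}|^2\Big)^{1/2}\le C^{k+1}(k!)^{3/2+\varepsilon}e^{-c|x|}. \tag{3}$$
*The $k$th derivatives of $f$, $\chi$ and $\xi$ are bounded on $I$ by $C^{k+1}(k!)^{3/2+\varepsilon}$. Almost surely, with a sample-dependent constant $C_*$,*
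$$\sup_I|\chi_0^{(k)}|\le C_*^{k+1}\,k!\,[\ln(k+2)]^{(1/2+\varepsilon)k}. \tag{4}$$

By the Denjoy–Carleman theorem, (4) makes $\chi_0$ quasi-analytic on $(0,\beta_c)$.

**Theorem 2.** *If $0<\beta<\beta_G$, then $r_N(\beta)\ge c$ for every sample and every $N$. If $\beta_G\le\beta<\beta_c$, the following hold.*

*(a) For large $N$, with probability at least $1-N^{-1/2}$,*
$$\frac{c}{\sqrt{\ln N}\,(\ln\ln N)^3}\le r_N(\beta)\le\frac{C\ln\ln N}{\sqrt{\ln N}}. \tag{5}$$

*(b) For small $\delta$ and $\delta^{-2}\le N\le\delta^{-6}$,*
$$\exp(-C\delta^{-2}|\ln\delta|^2)\le\mathbb P(r_N(\beta)\le\delta)\le\exp(-c\delta^{-2}|\ln\delta|^{-6}). \tag{6}$$

*(c) For infinitely many $k$,*
$$\mathbb E|\mathcal E^{(k)}(\beta)|\ge k!\,(c\sqrt k/\ln k)^k. \tag{7}$$
*Thus $\limsup_k\ln\mathbb E|\mathcal E^{(k)}(\beta)|/(k\ln k)=3/2$, and $\mathbb E[\mathcal E(\beta')\mathcal E(\beta'')]$ is not analytic at $\beta'=\beta''=\beta$.*

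The proofs use Griffiths' inequalities and the Fortuin–Kasteleyn (FK) representation [11] freely. Lebowitz's inequality [12] gives
$$0\le\langle\sigma_x\sigma_{x'};\sigma_y\sigma_{y'}\rangle\le\langle\sigma_x\sigma_y\rangle+\langle\sigma_x\sigma_{y'}\rangle. \tag{8}$$
If $x$ lies in a box $B$ and $y$ is not in its interior, Lieb's inequality [13] gives
$$\langle\sigma_x\sigma_y\rangle\le\langle\sigma_x\rangle_B^+\le\varphi_B(x):=\sum_{y'\in\partial B}\langle\sigma_x\sigma_{y'}\rangle_B, \tag{9}$$
where $+$ fixes the spins of the outermost layer $\partial B$.

We also use the two-constants theorem. Suppose $g$ is holomorphic, $|g|\le e^M$ on $|z-\beta|\le\delta$ with $M\ge0$, and $|g|\le\epsilon\le1$ on the real diameter. Then for $0<\mu\le1/4$,
$$|g|\le e^{2\mu M}\sqrt\epsilon\ \text{ on }|z-\beta|\le\mu\delta,\qquad |g^{(k)}(\beta)|\le k!\,(\mu\delta)^{-k}e^{2\mu M}\sqrt\epsilon. \tag{10}$$

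Our main tool is the fermionic network. Take a box $\Lambda$ with couplings $K_e\in[0,\infty]$, zero on edges leaving $\Lambda$, and put $\tan(\theta_e/2)=t_e=\tanh K_e$. A *corner* $a=(v,F)$ is a vertex $v\in\Lambda$ with an adjacent face $F$. Moving counterclockwise around $v$, it leaves one edge and enters the next. Every edge thus has two in-corners and two out-corners.

Choose a square root $\eta_a$ of the unit complex number pointing from $F$ to $v$. For an in-corner $a$ and an out-corner $b$ of $e$, set
$$U(b,a)=\sqrt2\,\mathrm{Re}(\eta_b\bar\eta_a)\times\begin{cases}\cos\theta_e&\text{if they share a vertex},\\ \sin\theta_e&\text{if they share a face}.\end{cases} \tag{11}$$
All other entries vanish. Number the corners of an edge $a_0,\dots,a_3$ clockwise, starting from an in-corner. With suitable signs of the $\eta$'s, the equation $\zeta=U\zeta$ at that edge reads
$$\zeta_1=\cos\theta\,\zeta_0+\sin\theta\,\zeta_2,\qquad\zeta_3=-\sin\theta\,\zeta_0+\cos\theta\,\zeta_2. \tag{12}$$
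So $U$ is orthogonal, and $\partial U/\partial\theta_e=\Omega_eU$, where $\Omega_e$ generates rotations of the two out-corners of $e$.

The matrix $A=1-U$ is the Kasteleyn matrix of the planar bipartite dimer model representing two Ising copies. We use the known identities [14–16]
$$\det A=\frac{2^{-|\Lambda|}Z^2}{\prod_e\cosh2K_e},\qquad A^{-1}=\tfrac12(1+G),\qquad G(a,b)=\pm\Big\langle\sigma_v\sigma_{v'}\prod_{e\in\gamma}e^{-2K_e\sigma_e}\Big\rangle. \tag{13}$$
Here $G$ is antisymmetric, $a=(v,F)\ne b=(v',F')$, and $\gamma$ is the set of edges crossed by a dual path from $F$ to $F'$. The sign does not depend on the couplings.

The identities continue to complex couplings. For real ones, the high-temperature expansion gives $|G(a,b)|\le\langle\sigma_v\sigma_{v'}\rangle$. Two corners of $e$ in the same face give $G=\pm\langle\sigma_e\rangle$.

Fix an edge $e$ of $\Lambda$, and order its out-corners $b_1,b_2$ so that $\Omega_e(b_1,b_2)=1$. Let $\psi_i=A^{-1}(\cdot,b_i)$, $\Psi=(\psi_1,\psi_2)^T$ and $w_g=\psi_1^T\Omega_g\psi_2$. Differentiating (13) and using $UA^{-1}=-A^{-T}$ gives, for $g\ne e$,
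$$\partial_{\theta_e}G=-2A^{-1}\Omega_eA^{-T}=-2(\psi_1\psi_2^T-\psi_2\psi_1^T),\qquad\langle\sigma_e;\sigma_g\rangle=-4\cos\theta_e\cos\theta_g\,w_g. \tag{14}$$

By (12), the matrix-valued flow $\Psi(a)\Psi(a)^T$ is conserved at every edge other than $e$, and therefore also at $e$. It has a potential $X$ on vertices and faces, with $X(v)-X(F)=\Psi(a)\Psi(a)^T$. The faces outside $\Lambda$ have equal potentials and are treated as one face. Put
$$q(u,u')=-\det[X(u)-X(u')],$$
and write $u\sim g$ for the two vertices and two faces at an edge $g$. The geometry in the next proof is that of Chelkak's s-embeddings [17]; see also [18].

**Lemma 1.** *We have $q\ge0$. Let $(v,F)$ be an out-corner of $e$, and $D(g)=\sum_{u\sim g}[q(u,v)+q(u,F)]$. Then for all $s>0$, with an absolute constant $C$,*
$$\sum_{g\ne e:\ D(g)<s}\sin2\theta_g\,w_g^2\le Cs. \tag{15}$$

*Proof.* Any two edges of $\Lambda$ lie on a common cycle, so $\langle\sigma_e;\sigma_g\rangle$ is a nonzero rational function of the $t$'s. By continuity we may assume that all edges of $\Lambda$ have angles in $(0,\pi/2)$ and, by (14), that $w_g<0$ for all $g\neq e$.

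For $M\in SL_2(\mathbb R)$, regard $M\Psi(a)$ as a complex number $\zeta_a$. Define $S$ by $S(v')-S(F')=\zeta_a^2$ for $a=(v',F')$. It encodes the traceless part of $MXM^T$. The points $S(u)$, $u\sim g$, form a quadrilateral $Q_g$ with sides $\zeta_0^2,-\zeta_1^2,\zeta_2^2,-\zeta_3^2$. For $g\ne e$, (12) gives its signed area as
$$-\sin\theta_g\cos\theta_g\,(|\zeta_0|^2+|\zeta_2|^2)\,w_g\ \ge\ \sin2\theta_g\,w_g^2>0.$$
Every side occurs in two quadrilaterals with opposite directions. Their winding numbers therefore sum to zero, and $Q_e$ has negative area.

By conservation of the flow, the two pairs of opposite sides of each quadrilateral have equal total length. If two opposite sides met at a point, equality in the triangle inequality would put that point on all four sides, and the area would vanish. So all the quadrilaterals are simple, and the $Q_g$ with $g\ne e$ tile $Q_e$ without overlap.

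Next, $S$ is injective. The vertices of $Q_e$ are distinct. Around any other $u$, the angles of the tiles sum to a positive multiple of $2\pi$, so these tiles cover a neighborhood of $S(u)$. A tile at a second point with the same image would overlap them or fail to be simple.

If $X(u)-X(u')$ were definite, some $M$ would make it scalar, giving $S(u)=S(u')$. Hence $q\ge0$.

Normalize $X(F)=0$ and $S(F)=0$. For $M=1$ the quadrilateral $Q_e$ has bounded size, which proves (15) for $s\ge1$. Also $|S(u)|^2-(\mathrm{tr}X(u))^2=4q(u,F)\ge0$, so $\|X\|\le C$.

Rotate the basis so that $\Psi(v,F)=(\alpha,0)^T$, where $\alpha\ge1/2$. Then
$$q(u,F)=X_{12}^2-X_{11}X_{22},\qquad q(u,v)=q(u,F)+\alpha^2X_{22}.$$
If $D(g)<s<1$, it follows that $|X_{22}|+X_{12}^2\le Cs$ at every $u\sim g$. For $M=\mathrm{diag}(s^{1/4},s^{-1/4})$, all these tiles lie in a disc of radius $C\sqrt s$. Comparing areas gives (15). ∎

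We now turn this area estimate into a zero-free region.

**Lemma 2.** *Let $E$ be any set of $n\ge2$ edges with couplings $zJ_e$, where $\mathrm{Re}\,z$ lies in a fixed compact subset of $(0,\infty)$. For real $z$, $\mathrm{Var}\,H\le Cn\ln^4n$. If $|\mathrm{Im}\,z|\le cn^{-1/2}(\ln n)^{-2}$, then $Z\ne0$ and all entries of $A^{-1}$ have modulus at most one.*

*Proof.* For the variance bound we may assume that $E$ is connected. Embed it in a box, with $\theta=0$ on the other edges.

*Step 1: a distance.* The expansion of $\det A$ runs over families of disjoint directed cycles of corners. Each cycle turns by $\pm2\pi$, so all terms are nonnegative. After normalization they define the dimer measure.

Let $n_a$ indicate that $a$ lies on a cycle, and define heights by $h(v)-h(F)=n_a$. The unused corners are determinantal with kernel $A^{-1}$. Thus $\mathrm{Var}\,n_a=1/4$ and $\mathrm{Cov}(n_a,n_b)=G(a,b)^2/4$ for $a\neq b$. Along a path of distinct corners from $u$ to $u'$, with alternating signs $s_a$,
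$$d(u,u'):=4\,\mathrm{Var}[h(u)-h(u')]=\sum_a1+\sum_{a,b}s_as_bG(a,b)^2. \tag{16}$$
Note that $\sqrt d$ obeys the triangle inequality, and $d(v,F)=1$ for a corner $(v,F)$.

Replacing $\theta$ by $\pi-\theta$ along a path from $x$ to $y$ in (13) gives the bosonization identity [15]: the mean of $(-1)^{h(x)-h(y)}$ is $\langle\sigma_x\sigma_y\rangle^2$.

For a positively weighted bipartite graph on a cylinder, the generating polynomial of the height change has only negative real roots [19, Theorem 1.1]. Puncturing the sphere at $x$ and $y$, we find that $h(x)-h(y)$ is a constant plus a sum of independent Bernoulli variables, with parameters $p_j$. Since $|1-2p_j|\le e^{-2p_j(1-p_j)}$,
$$\langle\sigma_x\sigma_y\rangle\le e^{-d(x,y)/4}. \tag{17}$$

*Step 2: revealing an edge.* Let $\omega_e\in\{0,1\}$ be the FK variables. Conditioning on $\omega_e=0$ or $1$ sets $\theta_e=0$ or $\pi/2$. For $g\ne e$,
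$$\mathrm{Cov}(\omega_e,\omega_g)=\frac{t_et_g}{(1+t_e)(1+t_g)}\langle\sigma_e;\sigma_g\rangle.$$
The probability that $\omega_e=1$ is $P=t_e(1+y)/(1+t_ey)$, where $y\in[0,1]$ is $\langle\sigma_e\rangle$ with $e$ deleted.

By (13), $G$ is affine in $P$, so $d$ is quadratic in $P$. Equations (14), (16) and the Cauchy–Binet formula give
$$\tfrac12\,\partial_P^2\,d(u,u')=-8\,(d\theta_e/dP)^2\,q(u,u')\le0. \tag{18}$$
Revealing an edge of $E$ therefore lowers $d(u,u')$ on average by at least $c\,q(u,u')$.

*Step 3: exploration.* A *state* has a set $E'\subset E$ of active edges with their original couplings. All other edges are frozen at $\theta=0$ or $\pi/2$. Through the frozen edges, the corners join into strands. The strands that are not closed are the arcs of a directed graph on $E'$, with in- and out-degrees two.

Fix a corner $o=(v,F)$ at a vertex of $E$. Call a state *connected* if this graph is connected and $o$ lies on one of its arcs. The initial state is connected. Put $\Phi(g)=\sum_{u\sim g}[d(u,v)+d(u,F)]$. We claim that in every connected state, with $\lambda=C\ln n$ and any real $\alpha_g$,
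$$\mathrm{Var}\sum_{g\in E'}\alpha_g\omega_g\le\sum_{g\in E'}\alpha_g^2\Big[1+\lambda\Big(\Phi(g)+\frac{|E'|}n\Big)\Big]. \tag{19}$$

This is clear for $|E'|=1$. For the induction, let $e$ be the edge where the arc through $o$ starts. Along the arc $\Psi$ is constant up to sign. So the first corner of the arc has the same two values of $X$ as $o$, and (15) applies with our fixed $v,F$.

Suppose first that both ways of freezing $e$ give connected states. By (14), the variance of the conditional mean given $\omega_e$ is at most
$$\alpha_e^2+C\Big(\sum_{g\ne e}|\alpha_gw_g|\Big)^2\le\alpha_e^2+C\sum_{g\ne e}\frac{w_g^2}{D(g)+1/n}\ \sum_{g\ne e}\alpha_g^2\Big(D(g)+\frac1n\Big),$$
with sums over active edges. A dyadic decomposition and (15) bound the first sum on the right by $C\ln n$. By Step 2, $\Phi(g)$ drops on average by at least $cD(g)$. Applying the induction hypothesis to the conditional variances proves (19).

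Suppose instead that freezing at $\theta^\circ$ gives a state that is not connected. The two passages through $e$ then lie in different components, one of which may be a closed strand. A directed graph with equal in- and out-degrees has no bridge, so the other freezing joins these components and gives a connected state.

Put $\nu=\tan(|\theta_e-\theta^\circ|/2)$, which equals $t_e$ or $e^{-2K_e}$. Changing the signs of all corners in one component sends $\nu$ to $-\nu$. So $\det A$ is even in $\nu$, and each entry of $G$ is even or odd.

Normalize the Boltzmann factor of $e$ to be affine in $\nu$. Then $\det A\propto Z^2/(1+\nu^2)$, and evenness forces $Z$ to be independent of $\nu$, whatever the other active couplings. Hence $\omega_e$ is independent of the other variables, and $P$ and $G$ are affine in $\nu$. It follows that $d=d_0+d_2\nu^2$, with $d_2\le0$ by (18).

The connected freezing is $\nu=1$. It leaves the law of the other variables unchanged and does not increase $\Phi$. The induction hypothesis again gives (19).

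*Step 4: localization.* Let $\Gamma$ be the covariance matrix of $(\omega_g)_{g\in E}$, and choose an endpoint $x_g$ of each edge. By (8), Griffiths' inequality and (17),
$$0\le\Gamma(e,g)\le Ce^{-d(x_e,x_g)/4}.$$
Deleting the entries with $d>4\ln n$ gives a matrix $\tilde\Gamma$ with $\|\Gamma-\tilde\Gamma\|\le C$.

Take $j=2\lceil\ln n\rceil$. The entry $\tilde\Gamma^j(e,e)$ involves only edges $g$ with $d(x_e,x_g)\le4j^2\ln n$. By (19), rooted at $x_e$, the restriction of $\Gamma$ to these edges has norm at most $C\ln^4n$. So $\mathrm{tr}\,\tilde\Gamma^j\le n(C\ln^4n)^j$, which gives $\|\Gamma\|\le C\ln^4n$ and the variance bound.

Finally, in the stated strip,
$$|Z(x+iy)|/Z(x)=\big|\langle e^{-iy(H-\langle H\rangle)}\rangle\big|\ge1-\tfrac12y^2\,\mathrm{Var}H\ge\tfrac12.$$
The numerator of $G$ in (13) is bounded in modulus by a real partition function with some couplings reversed, which is at most $Z(x)$. Thus $|G|\le2$. ∎

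We next bring in the disorder. Fix $\beta_1<\beta_c$ larger than all the inverse temperatures under consideration. The following finite-size argument is of a standard kind (cf. [20]).

**Lemma 3.** *For some $\kappa>0$, $\mathbb E\tau_{0x}(\beta_1)\le Ce^{-3\kappa|x|}$.*

*Proof.* For $y\in n\mathbb Z^2$, let $T_y$ be the cross of sites on the two lattice lines through $y$ within distance $n/2$ of $y$. Let $Y_y=\sum_{x\in T_y}\varphi_{\Lambda_n(y)}(x)$. Counting displacement vectors gives
$$\mathbb EY_y\le C\sum_{|x|\ge n/2}\mathbb E\tau_{0x}+Cn\sum_{|x_2|=n}\mathbb E\tau_{0x}.$$
Since $\chi(\beta_1)<\infty$, the right side has lower limit zero as $n\to\infty$.

By (9), $Y_y$ bounds the FK probability that $T_y$ is connected to $\partial\Lambda_n(y)$, whatever the configuration outside this box. An open path from $0$ to a distant $x$ produces a self-avoiding sequence of $j\ge c|x|/n$ such crosses, with consecutive centers at most $2n$ apart. There are at most $25^j$ sequences, and each contains $j/25$ disjoint boxes. So $\mathbb E\tau_{0x}\le25^j(\mathbb EY_0)^{j/25}$, which decays exponentially for a suitable $n$. ∎

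For large $V$ let $\varrho=\lceil\ln^2V\rceil$. Call a site $y$ *bad* if $\varphi_{\Lambda_\varrho(y)}(y)>e^{-\kappa\varrho}$ at $\beta_1$. Let $W_x$ be the connected component of $x$ in the union of $\Lambda_\varrho(x)$ and the bad sites. Call $x$ *$V$-regular* if $|W_x|\le V$. Lowering couplings preserves regularity. Put $\delta_V=c_0V^{-1/2}(\ln V)^{-2}$, with $c_0$ small.

**Lemma 4.** *A site fails to be $V$-regular with probability at most $e^{-cV/\ln^2V}$. Suppose all sites of a box are $V$-regular. Then for all edge sets $E_1\subset E$ of the box and $|z-\beta|\le\delta_V$,*
$$Z_E(z)\ne0,\qquad\Big|\Big\langle\prod_{e\in E_1}\sigma_e\Big\rangle_{E,z}\Big|\le C^{|E_1|}.$$

*Proof.* By Lemma 3, a site is bad with probability at most $e^{-\kappa\varrho}$. Tile the plane by squares of side $\varrho$. If $|W_x|>V$, there is a connected family of $j=\lceil V/\varrho^2\rceil$ squares containing $x$, all but at most $16$ of which contain a bad site. There are at most $C^j$ such families. In each, a fixed fraction of the squares depend on disjoint bonds. The probability is therefore at most $C^j(\varrho^2e^{-\kappa\varrho})^{cj}\le e^{-cV/\varrho}$.

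Let $E_x$ consist of the at most $4V$ edges of $E$ touching $W_x$. For each corner $a$ at $x$, take row $a$ of a matrix $\Pi$ from $A_{E_x}^{-1}$. Then $\Pi A_E=1+T$, where row $a$ of $T$ is that of $A_{E_x}^{-1}(A_E-A_{E_x})$.

The entries $A_{E_x}^{-1}(a,b)$ that contribute have $b$ at a site $y\notin W_x$ adjacent to $W_x$. Such a $y$ is not bad, and $|x-y|>\varrho$. By (9), these entries are at most $e^{-\kappa\varrho}$ for real $z\in(0,\beta_1]$. By Lemma 2, all entries are at most one for $|z-\beta|\le4\delta_V$.

Thus (10) bounds the absolute row sums of $T$ by $CVe^{-\kappa\varrho/2}\le1/2$ on $|z-\beta|\le\delta_V$. So $A_E$ is invertible there, with inverse entries at most $2$. By (13), $Z_E\ne0$ and $|\langle\sigma_e\rangle_E|\le4$.

Consequently $|Z_{E\setminus e}/Z_E|\le C$ for every $E$. Substituting $\sigma_e=(\cosh zJ_e-e^{-zJ_e\sigma_e})/\sinh zJ_e$ and expanding the product gives the last bound. ∎

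*Proof of Theorem 1.* Let $g$ be either $\langle\sigma_x\sigma_y\rangle_{\Lambda_{2R}}-\langle\sigma_x\sigma_y\rangle_{\Lambda_R}$ with $x,y\in\Lambda_{R/2}$, or $\langle\sigma_0\sigma_x\rangle_{\Lambda_R}$ with $|x|=R/2$. In the first case, switch on the extra bonds continuously and use (8). In both cases we find on $(0,\beta_1]$
$$0\le g\le\epsilon_R:=\min\Big(1,\ C\sum_{x\in\Lambda_{R/2}}\ \sum_{|y-x|\ge R/2}\tau_{xy}(\beta_1)\Big),\qquad\mathbb E\epsilon_R\le Ce^{-cR}.$$

Let $V_R$ be the least power of two, above a fixed large threshold, for which all sites of $\Lambda_{2R}$ are $V_R$-regular. Write $\sigma_x\sigma_y$ as a product along a path. Lemma 4 then gives $|g|\le e^{CR}$ within distance $\delta_{V_R}$ of $I$. By (10),
$$\sup_I|g^{(k)}|\le k!\,(\mu\delta_{V_R})^{-k}e^{2C\mu R}\sqrt{\epsilon_R}. \tag{20}$$

For dyadic $V$ we have $\mathbb P(V_R>V)\le CR^2e^{-cV/\ln^2V}$. Hence
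$$(\mathbb E\delta_{V_R}^{-4k})^{1/4}\le C^{k+1}(k+\ln R)^{(1/2+\varepsilon)k}\le C^{k+1}(k!)^{1/2+\varepsilon}R.$$
For a small fixed $\mu$, the Cauchy–Schwarz inequality now gives
$$\Big(\mathbb E\sup_I|g^{(k)}|^2\Big)^{1/2}\le C^{k+1}(k!)^{3/2+\varepsilon}e^{-cR}. \tag{21}$$

Summing over $R=2|x|,4|x|,\dots$ proves smoothness and (3). The bounds for $\chi$, for $\chi\xi^2$ and for $f'=2\,\mathbb E[J_{xy}\tau_{xy}]$ follow. The bound for $\xi$ follows because Gevrey classes are stable under composition with analytic functions.

By Borel–Cantelli, almost surely $\delta_{V_R}^{-1}\le(\ln R)^{1/2+\varepsilon}$ and $\epsilon_R\le e^{-cR}$ for large $R$. Insert these in (20), use $\sup_{R\ge2}(\ln R)^ke^{-cR}\le[C\ln(k+2)]^k$, and sum over $R$ and $x$. This gives (4). ∎

For the opposite bounds, let $\beta_G\le\beta<\beta_c$. Take $L$ large and $\Delta=C_0\ln L/L$, with $C_0$ a large constant. Call $\Lambda_{2L}$ the *core*.

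**Lemma 5.** *Let $2L\le N\le L^6$. Whatever the bonds outside the core, some choice of values $J,J'$ in the core gives $r_N(\beta)\le9\Delta$.*

*Proof.* Define $K^*$ by $e^{-2K^*}=\tanh K$, and let $m(K)=2K-2K^*$. Then $m(K_c)=0$ and $m'\ge2$. In the pure model with $K<K_c$, the exact correlation length and the standard correlation inequalities give $\langle\sigma_0\sigma_x\rangle\le e^{m(K)|x|}$ [21].

*Step 1: a critical pattern.* Put $\beta_0=\beta+\Delta$. Then $m(\beta_0J)\ge2J\Delta$ and $m(\beta_0J')\le-c$. Choose $J_j\in\{J,J'\}$, $j\in\mathbb Z$, greedily so that the sums of $m(\beta_0J_j)$ over all intervals are bounded by $C$. The *layered* couplings assign $J_j$ to the vertical edges of column $j$ and to the horizontal edges from column $j$ to $j+1$.

Take $\eta_a\in\{e^{\pm i\pi/8},e^{\pm3i\pi/8}\}$. For a function $Y$ on corners, let $Y_j^-$ and $Y_j^+$ be its values at the corners on the left and right of column $j$, indexed by height. On such sequences, let $\Sigma_F$ exchange the two corners sharing a face, and $\Sigma_v$ the two sharing a vertex. With $K_j$ the coupling of column $j$, (11) shows that $Y=UY$ is equivalent to
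$$Y_j^+=e^{-2K_j\Sigma_F}Y_j^-,\qquad Y_{j+1}^-=e^{2K_j^*\Sigma_v}Y_j^+. \tag{22}$$

At $\beta_0$, start from the constant sequence and from the alternating sequence. They are multiplied by $e^{-m(K_j)}$ and $e^{m(K_j)}$ per column, so they give bounded solutions $\phi_1,\phi_2$. At a vertical edge $e$ at the origin, $|\phi_1^T\Omega_e\phi_2|=2\cosh2K_0\ge2$.

Now let $A$ belong to the free layered box $\Lambda_{2L}$. The vectors $\rho_i=A\phi_i$ are bounded and supported on $O(L)$ corners of the outer face. Since $A^{-T}=1-A^{-1}$ and $\Omega_e\rho_i=0$, (14) gives
$$\phi_1^T\Omega_e\phi_2=-\tfrac12\,\rho_1^T(\partial_{\theta_e}G)\rho_2.$$
On the outer face $G=\pm\langle\sigma_y\sigma_{y'}\rangle$. So $\langle\sigma_e;\sigma_y\sigma_{y'}\rangle\ge cL^{-2}$ for some boundary sites $y,y'$. Forcing $\sigma_y=\sigma_{y'}$ raises $\langle\sigma_e\rangle$ by at least half this amount. Thus, in the layered box at $\beta_0$,
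$$\langle\sigma_e\rangle_{\Lambda_{2L}}^+-\langle\sigma_e\rangle_{\Lambda_{2L}}\ge cL^{-2}. \tag{23}$$

*Step 2: two frames.* Define two cores, both layered in $\Lambda_L$. The remaining core bonds all equal $J$ in the first, denoted $\uparrow$, and all equal $J'$ in the second, denoted $\downarrow$. Consider them inside $\Lambda_N$.

For $\downarrow$, (9) and the pure bound show that an open FK path crosses the frame with probability at most $CL^2e^{-cL}$. Otherwise, given the cluster of $\partial\Lambda_{2L}$, the measure on the rest of the core is free and is dominated by the free layered measure on $\Lambda_{2L}$.

The dual argument compares $\uparrow$ with the wired layered measure. Since $m(K^*)=-m(K)$, its error is $CL^2e^{-c\Delta L}$. For large $C_0$, (23) therefore gives
$$\langle\sigma_e\rangle^\uparrow-\langle\sigma_e\rangle^\downarrow\ge cL^{-2}\quad\text{at }\beta_0. \tag{24}$$

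*Step 3: a gap at slightly higher temperature.* Let the inverse temperature lie in $I_0=[\beta_0-2\Delta,\beta_0-\Delta]$. We claim that for the layered plane and finitely supported real $Y$,
$$\|(1-U)Y\|_2\ge c\Delta\|Y\|_2. \tag{25}$$
Let $\Xi$ collect the errors in (22). These equations are equivalent to $Y=UY$ edge by edge, so $\|\Xi\|\le C\|(1-U)Y\|$.

Put $B=\Sigma_v-\Sigma_F$. Along either flow $\dot y=\Sigma_vy$ or $\dot y=-\Sigma_Fy$, the form $\langle y,By\rangle$ has derivative $\|By\|^2$. Since $B^2$ commutes with both involutions, $\|By\|$ changes only by a bounded factor in one step of (22). The increments of the form telescope over all columns, so
$$c\|BY\|^2\le\|BY\|\,\|\Xi\|+\|\Xi\|^2.$$
Thus $\|BY\|\le C\|\Xi\|$.

We may now replace $\Sigma_v$ by $\Sigma_F$ in (22). This gives $Y_{j+1}^-=e^{-m(K_j)\Sigma_F}Y_j^-$, up to errors of total norm $C\|\Xi\|$. The sum of $m(K_j)$ over $i$ consecutive columns is at most $C-2J'\Delta i$. Solve forward where $\Sigma_F=-1$ and backward where $\Sigma_F=1$. Young's inequality gives $\|Y\|\le C\|\Xi\|/\Delta$, proving (25).

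For a corner $b$ of $e$, let $Y=(A_\uparrow^{-1}-A_\downarrow^{-1})(\cdot,b)$. It is bounded by one and solves the layered equation in $\Lambda_L$. Apply (25) to $uY$, where $u(x)=(e^{-\gamma|x|}-e^{-\gamma(L-2)})_+$. Commuting $u$ with $U$ gives
$$c\Delta\|uY\|\le C\gamma\,(\|uY\|+Le^{-\gamma L}).$$
With $\gamma$ a small multiple of $\Delta$, this yields
$$|\langle\sigma_e\rangle^\uparrow-\langle\sigma_e\rangle^\downarrow|\le CLe^{-c\Delta L}\quad\text{on }I_0. \tag{26}$$

*Step 4: a zero.* Let a tilde denote exchanging $J$ and $J'$ on $e$, and put
$$\mathcal F=\ln\frac{\tilde Z^\uparrow Z^\downarrow}{Z^\uparrow\tilde Z^\downarrow}.$$
We have $\tilde Z/Z=\cosh z(J-J')\pm\langle\sigma_e\rangle\sinh z(J-J')$. So for real $z$ near $\beta$, $|\mathcal F|$ is comparable to $|\langle\sigma_e\rangle^\uparrow-\langle\sigma_e\rangle^\downarrow|$.

Suppose none of the four partition functions vanishes in $|z-\beta_0|\le8\Delta$. The Borel–Carathéodory inequality gives $|\mathcal F|\le CN^2\le CL^{12}$ on $|z-\beta_0|\le4\Delta$. In this disc slit along $I_0$, the harmonic measure of the slit seen from $\beta_0$ is an absolute constant $\varpi>0$. The two-constants theorem, (24) and (26) give
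$$cL^{-2}\le CL^{12}\,(L^{1-cC_0})^{\varpi}.$$
This is false for large $C_0$ and $L$. So one of the four cores produces the required zero. ∎

Put $\ell=L^6$, $\delta=9\Delta$ and $k_0=\lceil C_1L^2\rceil$, with $C_1$ large. Superscripts $\mathcal P$ and $0$ will denote a core pattern $\mathcal P$ and the core with all bonds $J'$.

**Lemma 6.** *There is an event $\mathcal G$ of probability at least $1/2$, determined by the bonds of $\Lambda_\ell$ outside the core, on which one can choose $\mathcal P$ and $k\in(k_0,2k_0]$ with*
$$\big|\partial_\beta^k\ln(Z^{\mathcal P}/Z^0)\big|\ge k!\,(100\delta)^{-k}. \tag{27}$$
*This holds in every box containing $\Lambda_\ell$ with at most $e^{L^3}$ edges. The choices and the sign of the derivative do not depend on that box or on the bonds outside $\Lambda_\ell$.*

*Proof.* Let $\mathcal G$ require two conditions.

(G1) All sites of $\Lambda_\ell$ are $L$-regular when the bonds in the core and outside $\Lambda_\ell$ are set to $J'$.

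(G2) When all core bonds are set to $J$, $\langle\sigma_x\sigma_y\rangle_{\Lambda_\ell}\le e^{-\kappa\ell/4}$ at $\beta_1$ for all $x$ in the core and $y\in\Lambda_\ell$ with $|y|\ge\ell/3$.

By Lemma 4 and monotonicity, (G1) fails with probability $o(1)$. So does (G2), by Lemma 3, because fixing the core costs only a factor $e^{CL^2}$.

Work first in $\Lambda_\ell$, and take $\mathcal P$ from Lemma 5. By (G1) and Lemma 4, $g=Z^{\mathcal P}/Z^0$ is holomorphic with $|g|\le e^{CL^2}$ on $|z-\beta|\le\delta_L$. Also $g(\beta)\ge1$. By Jensen's formula, $g$ has $n\le k_0$ zeros $z_i$ in $|z-\beta|\le\delta_L/2$. Since $\delta/\delta_L\to0$, they include one within $\delta$ of $\beta$.

Divide $g$ by $\prod_i[(z-z_i)/\delta_L]$ and apply Borel–Carathéodory to the logarithm of the quotient. This gives
$$\frac{(\ln g)^{(k)}(\beta)}{(k-1)!}=-\sum_i(z_i-\beta)^{-k}+O\big(kL^2(2/\delta_L)^k\big).$$
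Turán's second main theorem [22] states that for complex $y_1,\dots,y_n$ with $\max|y_i|=1$,
$$\max_{k_0<k\le k_0+n}\Big|\sum_iy_i^k\Big|\ge\Big(\frac n{8e(k_0+n)}\Big)^n.$$
For $n\le k_0$ the right side is at least $64^{-k_0}$. So for some $k\in(k_0,2k_0]$ the sum over zeros has modulus at least $(64\delta)^{-k}$. For large $L$ this proves (27) in $\Lambda_\ell$, with a factor two to spare.

Now switch on the bonds of the larger box. By (8), (9) and (G2), the change in $\ln g$ is at most $e^{-c\ell}$ on $(0,\beta_1]$. In a disc of radius $ce^{-L^3}$ about $\beta$, every partition function involved satisfies $|Z(z)/Z(\beta)-1|\le1/2$, so the change is bounded there. By (10), its $k$th derivative is at most $e^{CL^5-cL^6}\le1$. ∎

*Proof of Theorem 2.* If $\beta<\beta_G$, choose $\beta_1<\beta_G$ and $\kappa$ small. Comparison with the pure model shows that no site is bad for a large fixed $V$. Lemma 4 gives $r_N\ge\delta_V$.

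For $\beta\ge\beta_G$, Lemma 4 and a union bound give the lower bound in (5), with $V=C\ln N(\ln\ln N)^2$. They give the upper bound in (6) with $V=c\delta^{-2}|\ln\delta|^{-4}$. The lower bound in (6) follows from Lemma 5 with $L=\lceil C\delta^{-1}|\ln\delta|\rceil$, since each core has probability at least $e^{-CL^2}$.

For the upper bound in (5), take $L=\lfloor c\sqrt{\ln N}\rfloor$, so that every core pattern has probability at least $N^{-1/2}$. Pack $\Lambda_N$ with disjoint translates of $\Lambda_\ell$, and reveal the bonds outside their cores. By Chernoff's bound and the pigeonhole principle, except with probability $e^{-N}$, at least $N^{1.9}$ translates satisfy $\mathcal G$ with the same $k$.

Sample each of these cores as a mixture. With probability $N^{-1/2}$ a fair coin chooses between its $\mathcal P$ and $0$; otherwise the residual law is used. Except with probability $e^{-N}$, at least $N^{1.3}$ coins are used. Condition on everything but the coins.

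By Lemma 6, each coin can be oriented so that turning it up increases $\partial_\beta^k\ln Z_N$ by at least $k!(100\delta)^{-k}$, whatever the other coins show. The outcomes with
$$|\partial_\beta^k\ln Z_N|<\tfrac12k!\,(100\delta)^{-k}$$
therefore form an antichain. As in the Erdős–Littlewood–Offord argument [23], Sperner's theorem bounds their probability by $N^{-0.65}$.

On the other hand, Borel–Carathéodory gives $|\partial_\beta^k\ln Z_N|\le CN^2k!\,[\min(r_N,1)]^{-k}$. Since $k\ge c\ln N$, we obtain $r_N\le C\delta$ outside the exceptional events. This completes (5).

For (7), use Lemma 6 in $\Lambda_\ell$ together with
$$\partial_\beta\ln(Z^{\mathcal P}/Z^0)=\sum_e\big(J_e^{\mathcal P}\langle\sigma_e\rangle^{\mathcal P}-J_e^0\langle\sigma_e\rangle^0\big).$$
By (8) and (G2), the terms with $e\not\subset\Lambda_{\ell/2}$ are at most $e^{-c\ell}$ on $(0,\beta_1]$. They are bounded in a disc of radius $c\ell^{-2}$, so (10) makes their $(k-1)$th derivatives negligible. Each of the two cores has probability at least $e^{-CL^2}$. Hence
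$$\sum_{k_0<k\le2k_0}\ \sum_{e\subset\Lambda_{\ell/2}}\frac{(100\delta)^k}{k!}\,\mathbb E\big|\partial_\beta^{k-1}\langle\sigma_e\rangle_{\Lambda_\ell}\big|\ge e^{-CL^2}.$$

For some $k$ and $e$, the expectation is thus at least $k!(c/\delta)^k$. By (21), summed over $R=\ell,2\ell,\dots$, passing to infinite volume changes it by at most one. Since $1/\delta\ge c\sqrt k/\ln k$, this proves (7).

With (3), the value $3/2$ follows. Finally, the mixed derivative of order $(k,k)$ of $\mathbb E[\mathcal E(\beta')\mathcal E(\beta'')]$ at $(\beta,\beta)$ is $\mathbb E[\mathcal E^{(k)}(\beta)^2]$. By (7), it violates every analytic bound $C^{k+1}(k!)^2$. ∎

We add three comments. (i) The smooth curves of [6] agree with Theorem 1, but they cannot exclude the singularity. By (5), a zero within $\delta$ of a given temperature typically appears only in samples of side $\exp(\delta^{-2+o(1)})$.

(ii) The lower bound (7) concerns the modulus of a derivative, taken before averaging. We have not excluded cancellations in the signed average, so we do not claim that $f$ or $\chi$ is itself nonanalytic. Nor do we claim a positive limiting density of zeros.

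(iii) Here $\beta_c$ is defined by the divergence of $\chi$. Its identification with the self-dual point at $p=1/2$ is neither used nor proved, and the critical exponents discussed in [6] are not addressed.

In summary, the averaged observables of the two dimensional random bond ferromagnet are smooth at every temperature above criticality, yet partition function zeros approach every point of the Griffiths phase. Up to logarithms, a zero at distance $1/L$ requires a region of $L^2$ bonds, and such a region suffices. This balance fixes the exponents $1/2$, $2$ and $3/2$ in Theorem 2.
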